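\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Mm}{\mathcal{M}^-}
\newcommand{\Mp}{\mathcal{M}^+}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[The sharp H\"older threshold]{The sharp H\"older threshold in error estimates for nonhomogeneous nonlinear uniformly elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much regularity in space is needed for an error estimate between viscosity solutions and $\delta$-viscosity solutions of a uniformly elliptic equation $F(D^2u,x)=0$. Suppose $F$ is $\beta$-H\"older in $x$, with linear growth in the Hessian. An algebraic estimate holds for all dimensions and ellipticity constants if and only if $\beta\geq 1/2$. For $C^{1,\alpha}$ solutions the condition becomes $\beta\geq(1-\alpha)/(2-\alpha)$. Below these thresholds we construct Dirichlet problems with infinitely many viscosity solutions. The estimate also gives a rate of convergence for monotone schemes on arbitrary meshes.
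\end{abstract}
\maketitle

\section{Introduction}
We find the range of H\"older exponents for which $\delta$-viscosity solutions approximate the viscosity solution of
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
F(D^2u,x)=0&\quad\text{in }U\subset\rr^n,\\
u=g&\quad\text{on }\partial U.
\end{array}\right.
\end{equation}
Here $F$ is defined on $\mathcal S_n\times U$, where $\mathcal S_n$ denotes the symmetric matrices with the operator norm. A right-hand side $f(x)$ is regarded as part of $F$. Our hypotheses are:
\begin{itemize}
\item[(F1)] there are $0<\lambda\leq\Lambda$ such that, whenever $Y\geq0$,
\[\lambda\|Y\|\leq F(X+Y,x)-F(X,x)\leq\Lambda\|Y\|;\]
\item[(F2)] there are $\kappa>0$ and $\beta\in(0,1]$ such that $|F(0,x)|\leq\kappa$ and
\[|F(X,x)-F(X,y)|\leq\kappa|x-y|^\beta(1+\|X\|);\]
\item[(U1)] $U$ is bounded and open, and satisfies a uniform exterior ball condition;
\item[(G1)] $g$ is H\"older continuous on $\bar U$.
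\end{itemize}
No convexity is assumed, so Isaacs equations are included.

A $\delta$-viscosity solution, or $\delta$-solution, is tested only by paraboloids that stay on one side of it throughout a ball of radius $\delta$; see Section \ref{sec:prelim}. We write $U_\delta$ for the set of points of $U$ at distance greater than $\delta$ from $\partial U$. The following is a simplified form of our estimate. The full version is Theorem \ref{thm:full}.

\begin{thm}\label{thm:main}
Assume (F1), (F2), (U1), (G1), and let $u$ be a viscosity solution of \eqref{eq}. Suppose that either
\[
\beta\geq\frac12,\qquad\text{or}\qquad u\in C^{1,\alpha}(\bar U)\ \text{ and }\ \beta\geq\frac{1-\alpha}{2-\alpha}\ \text{ for some }\alpha\in(0,1).
\]
Then there are positive constants $C$, $\gamma$, $\delta_0$ such that every $\delta$-solution $v$ with $\delta\leq\delta_0$ satisfies
\[
\sup_U|u-v|\leq\sup_{U\setminus U_\delta}|u-v|+C\delta^\gamma .
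\]
\end{thm}

The constants do not depend on $v$, and no modulus of continuity is required of $v$. A viscosity solution is a $\delta$-solution for every $\delta$, so any estimate of this kind implies uniqueness for \eqref{eq}. Our second result therefore shows that neither threshold can be lowered.

\begin{thm}\label{thm:counter}
Let $\alpha\in(0,1)$ and $0<\beta<\frac{1-\alpha}{2-\alpha}$. Let $k>1+1/\alpha$ be an integer and let $n\geq k(2k+3)$. There is an $F$ satisfying (F1) and (F2) in $B_1\subset\rr^n$ such that $F(D^2u,x)=0$ has infinitely many viscosity solutions in $C^{1,\alpha}(\bar B_1)$ with the same boundary values.
\end{thm}

In particular, uniqueness fails for every $\beta<1/2$ when $n$ is large enough, and for every $\beta<1/3$ when $n\geq27$.

Caffarelli and Souganidis \cite{CS1,CS2} introduced $\delta$-solutions and obtained algebraic rates for equations of the form $F(D^2u)=f(x)$. Turanova \cite{Tur} treated $x$-dependent nonlinearities and uniformly H\"older continuous $\delta$-solutions. Her theorem assumes $\beta=1$, and she remarks that $\beta$ close to $1$ is enough. Krylov \cite{Kr1,Kr2} obtained rates for particular finite difference approximations of Isaacs equations. In \cite{Kr2} he reached $\beta=(4-3\alpha)/(8-4\alpha)$, where $\alpha$ is the exponent of an interior $C^{1,\alpha}$ estimate. This value is larger than $(1-\alpha)/(2-\alpha)$.

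Uniqueness alone was proved by Ishii and Lions \cite{IL} for $\beta>1/2$, and by Trudinger \cite{Tr1,Tr2} and Jensen and \'Swi\k{e}ch \cite{JS} for $\beta$ slightly below $1/2$, by an amount that depends on the ellipticity. The argument of \cite[Section 5.A]{CIL} gives uniqueness of $C^{1,\alpha}$ solutions when $\beta>(1-\alpha)/(2-\alpha)$. Theorem \ref{thm:full} covers the endpoint, and for fixed $n,\lambda,\Lambda$ it covers an interval below the endpoint. In the other direction, Nadirashvili \cite{Na} proved nonuniqueness for linear equations with measurable coefficients. We know of no earlier example of nonuniqueness under (F1) and (F2), for any $\beta>0$.

The example rests on a new solution of an equation $F_0(D^2u)=0$, whose Hessian blows up on a Cantor set of dimension arbitrarily close to $n$. As in the work of Nadirashvili and Vl\u{a}du\c{t} \cite{NV1,NV2}, we build a function whose Hessians have uniformly indefinite differences, and find the equation afterwards. We do not use their algebraic examples. The closest construction is that of Chu \cite{Chu}, who adds disjoint cut-off singular profiles to a harmonic cubic that dominates the cut-off errors. His solutions are $C^{1,1}$. We iterate this kind of domination over infinitely many generations of anisotropic boxes.

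\begin{rem}\label{rem:limits}
Three questions are not settled here. First, the dimension in Theorem \ref{thm:counter} tends to infinity as $\beta\uparrow1/2$, so we do not determine the threshold in a fixed dimension. Second, our $F$ can be written as an Isaacs operator, but with free terms that are unbounded in the controls. The example therefore does not apply to the narrower class in \cite{Kr2}. Third, as in the earlier work, the exponent $\gamma$ depends on the ellipticity constants, and we do not claim that it is optimal.
\end{rem}

We also obtain a rate for finite difference approximations $F_h$ on $U\cap h\mathbb Z^n$. The definitions, and a version for arbitrary meshes, are in Section \ref{sec:schemes}.

\begin{thm}\label{thm:scheme}
Under the hypotheses of Theorem \ref{thm:main}, let $F_h$ be a monotone scheme whose stencil radius and consistency error on paraboloids are $O(h)$. If $F_h[v_h]=0$ at the interior mesh points and $v_h=g$ at the remaining ones, then $|u-v_h|\leq Ch^\gamma$ on the mesh for all small $h$, with some $\gamma>0$.
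\end{thm}

Section \ref{sec:prelim} collects definitions and known results and outlines the proofs. Section \ref{sec:pert} introduces a perturbed equation, and Section \ref{sec:contact} proves a lemma on contact sets. Sections \ref{sec:A} and \ref{sec:B} compare the solution of the perturbed equation with $u$ and with $v$. Theorems \ref{thm:main} and \ref{thm:scheme} follow in Sections \ref{sec:proof} and \ref{sec:schemes}. Sections \ref{sec:sing} and \ref{sec:counter}, which can be read independently of the rest, prove Theorem \ref{thm:counter}.

\section{Preliminaries and outline}\label{sec:prelim}
\subsection{Notation}
We put $d(x)=\dist(x,\partial U)$, and $V_r=\{x\in V:\dist(x,\partial V)>r\}$ for an open set $V$. A \emph{paraboloid} is a polynomial of degree at most two. A function is \emph{twice differentiable} at a point if it has a second order Taylor expansion there. A constant is \emph{universal} if it depends only on $n,\lambda,\Lambda$.

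Let $\lambda_0=\lambda/(2n)$, and let $\Mm(X)$ and $\Mp(X)$ be the infimum and supremum of $\tr(aX)$ over $\lambda_0I\leq a\leq2\Lambda I$. Splitting $Y$ into its positive and negative parts, we see from (F1) that
\begin{equation}\label{room}
F(X+Y,x)-F(X,x)\geq\Mm(Y)+\lambda_0\|Y\|\qquad\text{for all }X,Y\in\mathcal S_n .
\end{equation}
For a constant $f\geq0$, we write $w\in S(f)$ if $w$ is continuous and satisfies $\Mm(D^2w)\leq f$ and $\Mp(D^2w)\geq-f$ in the viscosity sense.

\subsection{Notions of solution}
Solutions of \eqref{eq} are viscosity solutions in $C(\bar U)$; see \cite{CIL}. To treat $\delta$-solutions and schemes together, we allow infinite values and an error in the equation.

\begin{defn}
Let $\delta>0$ and $\omega\geq0$. A lower semicontinuous $v:U\to(-\infty,+\infty]$ is a \emph{$(\delta,\omega)$-supersolution} if
\[F(D^2P,x)\leq\omega(1+\|D^2P\|)\]
whenever $x\in U_\delta$ and $P$ is a paraboloid with $P\leq v$ in $B_\delta(x)$ and $P(x)=v(x)$. We call $v$ a \emph{$(\delta,\omega)$-subsolution} if $-v$ is a $(\delta,\omega)$-supersolution for $-F(-X,x)$. A \emph{$\delta$-solution} is a function with both properties for $\omega=0$.
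\end{defn}

\subsection{Known results}
Let $\Theta_r(w)(x)$ be the least $t\in[0,\infty]$ such that $|w-l|\leq t|\cdot-x|^2$ in $B_r(x)$ for some affine $l$.

\begin{prop}\label{known}
There are universal constants $C$ and $\ep,\alpha_0,c\in(0,1)$ with the following properties.
\begin{itemize}
\item[(a)] If $0\leq w\in S(f)$ in $B_{2r}(x)$, then $\sup_{B_r(x)}w\leq C(w(x)+r^2f)$.
\item[(b)] If $w\in S(f)$ in a bounded open set $V$, then
\[\int_{V_{2r}}\Theta_r(w)^\ep\leq C|V|\,\big(r^{-2}\|w\|_{L^\infty(V)}+f\big)^\ep.\]
\item[(c)] Let $F$ be continuous and satisfy (F1). Suppose that $|F(0,x)|\leq\kappa$ and $|F(X,x)-F(X,y)|\leq c(1+\|X\|)$ in $B_r$, where $r\leq1$. Then every solution of $F(D^2w,x)=0$ in $B_r$ satisfies
\[r\|Dw\|_{L^\infty(B_{r/2})}+r^{1+\alpha_0}[Dw]_{C^{0,\alpha_0}(B_{r/2})}\leq C(\|w\|_{L^\infty(B_r)}+1+\kappa).\]
\end{itemize}
\end{prop}

Part (a) is the Harnack inequality \cite[Theorem 4.3]{CC}. Part (b) is the $W^{2,\ep}$ estimate of Lin \cite{Lin}. It follows from \cite[Proposition 3.1]{ASS} by subtracting a paraboloid, scaling and covering. Part (c) is Caffarelli's interior estimate; see \cite[Chapter 8]{CC} and \cite{Sw}. The letter $\ep$ will always denote the exponent in (b).

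We also need the standard theory when the dependence on $x$ does not grow with the Hessian.

\begin{prop}\label{known2}
Assume (U1). Suppose that $\Mm(Y)\leq G(X+Y,x)-G(X,x)\leq\Mp(Y)$ and $|G(X,x)-G(X,y)|\leq L|x-y|$. Then $G(D^2w,x)=0$ has a unique solution in $C(\bar U)$ with given continuous boundary values. Moreover, $w(\cdot+z)-w\in S(L|z|)$ in $U_{|z|}$.
\end{prop}

The first assertion follows from comparison and Perron's method \cite[Sections 3, 4 and 5.C]{CIL}. The second follows from the theorem on sums \cite[Theorem 3.2]{CIL}; compare \cite[Theorem 5.3]{CC}.

We measure the regularity of $u$ by the following condition, in which $\alpha,\eta\in(0,1)$:
\begin{equation}\label{R}
\|u\|_{C^{0,\eta}(\bar U)}\leq N,\qquad \|u\|_{C^{1,\alpha}(B_{r/2}(x))}\leq Nr^{-2}\quad\text{if }B_r(x)\subset U,\ r\leq1 .
\end{equation}
Under (F1), (F2), (U1), (G1), every solution of \eqref{eq} satisfies \eqref{R} with $\alpha=\alpha_0$ and some $\eta,N$. This follows from Proposition \ref{known}(c) and the global H\"older estimate \cite[Section 4.3]{CC}, for which (U1) supplies the barriers.

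\subsection{Outline of the proofs}
To bound $u-v$, we replace $F$ by a smaller operator $F_K$ that is Lipschitz in $x$, uniformly in the Hessian. Its solution $u_K$ has second order expansions with cubic error outside a small set. This lets us compare $u_K$ with $v$ by the method of \cite{CS1}.

The exponent $\beta$ matters when we compare $u$ with $u_K$. Following \cite[Section 5.A]{CIL} and \cite{Kr2}, we subtract a mollification of $u$ and take a sup-convolution. At $\beta=(1-\alpha)/(2-\alpha)$ the resulting error in the equation is no longer uniformly small. However, it is small wherever $D^2u_K$ is not too large. Proposition \ref{known}(b) then makes it small in $L^n$, which is enough.

For the example, we split $\rr^n$ into $k$ blocks of variables. We start from a harmonic cubic whose Hessian in one block determines the point. We add cut-off cubics that oscillate rapidly in all the \emph{other} blocks. They create large Hessians, but differences of Hessians stay indefinite in the chosen block. We then repeat the step inside each new piece, using the next block. The limit $u$ is singular on a set $\Sigma$ of almost full dimension. Such a set carries a measure whose Green potential $w$ is almost $C^{1,1}$. The matrix $D^2w$ is traceless off $\Sigma$, and it is smaller than $D^2u$ by a power of the distance to $\Sigma$. This allows one H\"older continuous equation to be solved by $u+tw$ for all small $t$.

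\section{A perturbation of the nonlinearity}\label{sec:pert}
In Sections \ref{sec:pert}--\ref{sec:schemes} we assume (F1), (F2), (U1), and fix a solution $u$ satisfying \eqref{R}. Constants $C,c>0$ may depend on $n,\lambda,\Lambda,\kappa,\alpha,\beta,\eta,N$ and $U$. The parameter $K$ is always larger than such a constant. After translating and adding a constant, we may assume that $0\in U$ and $u\geq0$.

Put $L=K^{3/\beta}$ and
\[
\tilde F(X,x)=\min\{F(X,x),\ \Mm(X+2KI)\},\qquad F_K(X,x)=\inf_{y\in U}\{\tilde F(X,y)+L|x-y|\}.
\]
This combines Krylov's truncation \cite{Kr2} with a perturbation in $x$ in the spirit of \cite{Tur}. By construction, $F_K\leq F$, $|F_K(0,x)|\leq\kappa$, and $F_K$ satisfies the hypotheses of Proposition \ref{known2}. Let $u_K$ solve
\[F_K(D^2u_K,x)=0\ \text{ in }U,\qquad u_K=u\ \text{ on }\partial U.\]
Then $u_K\in S(\kappa)$.

\begin{lem}\label{lem:FK}
If $X\geq-2KI$, then $F_K(X,x)\geq\min\{F(X,x),0\}-K^{-1}$.
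\end{lem}
\begin{proof}
By \eqref{room}, $\tilde F(X,x)=\Mm(X+2KI)$ for all $x$ once $\|X\|\geq CK$. Hence, for every $X$,
\[|\tilde F(X,x)-\tilde F(X,y)|\leq CK|x-y|^\beta\leq CKL^{-\beta}(1+L|x-y|)\leq K^{-1}+L|x-y|.\]
Thus $F_K\geq\tilde F-K^{-1}$. Finally, $\Mm(X+2KI)\geq0$ when $X\geq-2KI$.
\end{proof}

\begin{lem}\label{lem:barrier}
We have $|u_K-u|\leq Cd^{\eta/2}$ in $U$. If $\delta+\omega$ is small and $v$ is a $(\delta,\omega)$-supersolution with $v\geq u$ in $U\setminus U_\delta$, then $v\geq u-Cd^{\eta/2}$ in $U$.
\end{lem}
\begin{proof}
Fix $x_0\in\partial U$ and an exterior ball at $x_0$ of fixed radius $2r_0$. Let $y_0$ be the midpoint between $x_0$ and its center. For a large universal $p$, the function $\zeta(x)=r_0^{-p}-|x-y_0|^{-p}$ satisfies, in $\bar U$,
\[c|x-x_0|^2\leq\zeta\leq C|x-x_0|,\qquad\Mm(-D^2\zeta)\geq c,\qquad\|D^2\zeta\|+|D^3\zeta|\leq C.\]
For $0<t\leq(\diam U)^{1/2}$, set $\varphi=u(x_0)-Nt^\eta-A\zeta$, where $A=C_1t^{\eta-2}$. Since $|x-x_0|^\eta\leq t^\eta+t^{\eta-2}|x-x_0|^2$, we have $\varphi\leq u$ if $C_1$ is large.

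Suppose that $v-\varphi$ takes a negative value. Then it attains its minimum at some $x\in U_\delta$. Up to an additive constant, the Taylor paraboloid of $\varphi$ at $x$, minus $CA\delta|\cdot-x|^2$, touches $v$ from below in $B_\delta(x)$. Since $F\geq\Mm-\kappa$, we obtain
\[cA-CA\delta-\kappa\leq\omega(1+CA).\]
This is false for large $C_1$ and small $\delta+\omega$. Hence $v\geq\varphi$. Given $x$, choose $x_0$ nearest to $x$ and $t=d(x)^{1/2}$ to get the bound on $v$.

The function $\varphi$ satisfies $\Mm(D^2\varphi)>\kappa$, so also $u_K\geq\varphi$. The upper bound for $u_K$ follows by changing signs.
\end{proof}

Let $\Psi(x)$ be the least $t$ such that $|u_K-P|\leq t|\cdot-x|^3$ in $B_{1/L}(x)$ for some paraboloid $P$.

\begin{lem}\label{lem:W3}
We have $\int_{U_{1/K}}\Psi^\ep\leq CL^{3\ep}$. In particular, $u_K$ is twice differentiable almost everywhere in $U_{1/K}$.
\end{lem}
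\begin{proof}
The operator $F_K$ satisfies (F1) with universal constants. Proposition \ref{known}(c), on balls of radius $c/L$, shows that $u_K\in C^1(U)$ and $|Du_K|\leq CL$ in $U_{1/L}$. Passing to the limit in difference quotients, Proposition \ref{known2} gives $\partial_iu_K\in S(L)$. Integration along segments gives $\Psi\leq C\max_i\Theta_{1/L}(\partial_iu_K)$. Now apply Proposition \ref{known}(b) with $V=U_{1/L}$ and $r=1/L$.
\end{proof}

\section{A lemma on contact sets}\label{sec:contact}
Both comparisons use the following form of the Alexandrov--Bakelman--Pucci argument.

\begin{lem}\label{lem:contact}
Let $R\geq1$ and $\varrho\in(0,1)$. Let $W=w+\phi$, where $w\in S(\kappa)$ is bounded in $U$ and twice differentiable a.e.\ in $U_\varrho$, and $\phi+\frac R2|x|^2$ is finite and convex on $\rr^n$. Suppose that
\begin{equation}\label{big}
\sup_UW>\sup_{U\setminus U_\varrho}W+\varrho\diam U .
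\end{equation}
Let $\CC$ be the set of points at which $W(x)-p\cdot x$ attains its maximum over $U$ for some $|p|\leq\varrho$. Then $\CC$ is a compact subset of $U_\varrho$, we have $W\geq\sup_UW-\varrho\diam U$ on $\CC$, and
\[-CRI\leq D^2W\leq0\ \text{ a.e.\ on }\CC,\qquad |B_\varrho|\leq\int_\CC\|D^2W\|^n.\]
\end{lem}
\begin{proof}
By \eqref{big}, the maximum is attained for every $|p|\leq\varrho$, and the first two assertions hold. Let $x\in\CC$ correspond to $p$. Choose an affine $l$ with $l(x)=\phi(x)$ and $\phi\geq l-\frac R2|\cdot-x|^2$. Then
\[0\leq W(x)+p\cdot(y-x)-W(y)\leq W(x)+p\cdot(y-x)-w(y)-l(y)+\tfrac R2|y-x|^2.\]
As a function of $y$, the right-hand side belongs to $S(CR)$ and vanishes at $x$. By the Harnack inequality,
\begin{equation}\label{twosided}
0\leq W(x)+p\cdot(y-x)-W(y)\leq CR|y-x|^2\qquad\text{for }|y-x|\leq\varrho/2 .
\end{equation}
This gives the bounds on $D^2W$.

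Let $\Gamma$ be the infimum of the affine functions of slope at most $\varrho$ that lie above $W$. It is concave and equals $W$ on $\CC$, and \eqref{twosided} also holds for $\Gamma$. Thus $D\Gamma(x)=p$. If $x,x'\in\CC$ and $|x-x'|\leq\varrho/4$, the two tangent planes differ by at most $CR|x-x'|^2$ on $B_{|x-x'|}(x)$. Hence $D\Gamma$ is a Lipschitz map from $\CC$ onto $\bar B_\varrho$. The area formula and Alexandrov's theorem give $|B_\varrho|\leq\int_\CC|\det D^2\Gamma|$. Finally, $D^2W\leq D^2\Gamma\leq0$ a.e.\ on $\CC$.
\end{proof}

\section{The estimate between $u$ and $u_K$}\label{sec:A}
Define the universal constant
\[\vartheta=\frac{2n-2\ep}{2n-\ep}\in(0,1).\]

\begin{prop}\label{prop:A}
If $\beta>\vartheta\frac{1-\alpha}{2-\alpha}$, there is $\tau=\tau(n,\lambda,\Lambda,\alpha,\beta)\in(0,1)$ such that $u-u_K\leq CK^{-\tau\eta/2}$ in $U$.
\end{prop}
\begin{proof}
\textbf{Step one: parameters.} Let
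\[q=1-4\tau+\frac{(1-10\tau)\alpha}{2(1-\alpha)}.\]
As $\tau\to0$, $q$ tends to $q_0=\frac{2-\alpha}{2(1-\alpha)}>1$. The hypothesis on $\beta$ is equivalent to $(1-2\beta q_0)(n-\ep)<\beta q_0\ep$. We may therefore fix $\tau\in(0,1/10)$ such that $q>1$, $\beta q>2\tau$, and
\begin{equation}\label{tau}
(1-2\beta q)^+(n-\ep)-\beta q\ep+2\tau\ep<-n\tau .
\end{equation}
Define $\varrho$, $r$ and $h$ by
\[\varrho=K^{-\tau},\qquad r^{2\alpha-2}=K^{1-10\tau},\qquad h=K^{4\tau-1}r^\alpha=K^{-q}.\]

Let $\hat u$ be the product of $u$ and a standard cut-off with values in $[0,1]$ that equals $1$ on $U_{\varrho/2}$ and is supported in $U_{\varrho/4}$. Then $\hat u\leq u$ in $U$, and \eqref{R} gives $[D\hat u]_{C^{0,\alpha}(\rr^n)}\leq C\varrho^{-4}$. The mollification $\psi$ of $\hat u$ at scale $r$ therefore satisfies
\begin{equation}\label{moll}
|D(\hat u-\psi)|\leq CKh,\qquad\|D^2\psi\|\leq CK^{4\tau}r^{\alpha-1}\leq K^{1/2},\qquad h|D^3\psi|\leq C\varrho^2 .
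\end{equation}
Set
\[\bar u(y)=\psi(y)+\max_{x\in\rr^n}\Big\{(\hat u-\psi)(x)-\frac K2|x-y|^2\Big\}.\]
By \eqref{moll}, every maximizer satisfies $|x-y|\leq Ch$. Also $0\leq\bar u-\hat u\leq CKh^2\leq C/K$, and $\bar u+K|y|^2$ is convex.

\textbf{Step two: an inequality for $\bar u$.} Let $\bar u$ be twice differentiable at $y\in U_\varrho$, and let $x$ be a corresponding maximizer. Then $\hat u=u$ near $x$. Put
\[Z=D^2(\bar u-\psi)(y),\qquad t=(K+\|Z\|)^{-1}.\]
For small $e\in\rr^n$,
\[(u-\psi)(x+e)\leq(\bar u-\psi)(y+e-tZe)+\frac K2|x-y+tZe|^2,\]
with equality at $e=0$. The Hessian of the right-hand side at $e=0$ is
\[Z-2tZ^2+t^2Z^2(Z+KI)\leq Z-tZ^2 .\]
Since $u$ is a subsolution, $F(Z-tZ^2+D^2\psi(x),x)\geq0$. By (F1), (F2) and \eqref{moll},
\begin{equation}\label{gain}
F(D^2\bar u(y),y)\geq\frac{\lambda\|Z\|^2}{K+\|Z\|}-C\varrho^2-Ch^\beta\big(1+\|D^2\bar u(y)\|\big).
\end{equation}

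\textbf{Step three: the contact set.} Let $W=\bar u-u_K$. By Lemma \ref{lem:barrier}, both $W$ and $u-u_K$ are at most $C\varrho^{\eta/2}$ in $U\setminus U_\varrho$. In $U_\varrho$ we have $u-u_K\leq W$. So it suffices to show that \eqref{big} fails.

Suppose that it holds, and apply Lemma \ref{lem:contact} with $w=-u_K$, $\phi=\bar u$ and $R=2K$. Almost everywhere on $\CC$,
\[F_K(D^2\bar u,y)\leq F_K(D^2u_K,y)+\Mp(D^2W)\leq-\lambda_0\|D^2W\|.\]
We combine this with Lemma \ref{lem:FK} and \eqref{gain}. Since $K^{-1}$ and $h^\beta$ are at most $\varrho^2$, we get
\begin{equation}\label{both}
\lambda_0\|D^2W\|\leq C\varrho^2+\Big(Ch^\beta\|D^2\bar u\|-\frac{\lambda\|Z\|^2}{K+\|Z\|}\Big)^+ .
\end{equation}
We use \eqref{both} in two ways. First, $\|D^2\bar u\|\leq\|Z\|+K^{1/2}$. Treating $\|Z\|\leq K$ and $\|Z\|>K$ separately, we find
\[\|D^2W\|\leq C(1+Kh^{2\beta}).\]
Second, $\|D^2\bar u\|\leq\|D^2u_K\|+\|D^2W\|$. The last term can be absorbed, so
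\[\|D^2W\|\leq C(\varrho^2+h^\beta\|D^2u_K\|).\]
Together these give
\[\|D^2W\|^n\leq C\varrho^{2n}+C(1+Kh^{2\beta})^{n-\ep}h^{\beta\ep}\|D^2u_K\|^\ep\qquad\text{a.e.\ on }\CC.\]
Proposition \ref{known}(b) gives $\int_{U_\varrho}\|D^2u_K\|^\ep\leq C\varrho^{-2\ep}$. Lemma \ref{lem:contact} now yields
\[\varrho^n\leq C\varrho^{2n}+C(1+K^{1-2\beta q})^{n-\ep}K^{-\beta q\ep+2\tau\ep}.\]
By \eqref{tau}, the right-hand side is $o(\varrho^n)$ as $K\to\infty$. This is a contradiction for large $K$.
\end{proof}

\section{The estimate between $u_K$ and $\delta$-supersolutions}\label{sec:B}
The next result holds for every $\beta\in(0,1]$.

\begin{prop}\label{prop:B}
Let $m=2+\frac3\beta(3+\frac{6n}\ep)$. Suppose that $\delta+\omega\leq K^{-m}$, and that $v$ is a $(\delta,\omega)$-supersolution with $v\geq u$ in $U\setminus U_\delta$. Then $u_K-v\leq CK^{-\eta/2}$ in $U$.
\end{prop}
\begin{proof}
Put $\varrho=1/K$, $R=L^4$ and $t=L^{3+6n/\ep}$, so that $\delta+\omega\leq\varrho^2/t$. For $x,y\in U$, let
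\[\Phi(x,y)=u_K(x)-v(y)-\frac R2|x-y|^2,\qquad W(x)=\sup_{y\in U}\Phi(x,y)+\frac\varrho2|x|^2.\]
By Lemma \ref{lem:barrier}, $u_K$ and $-v$ are bounded above by $C$. Thus $\Phi(x,y)\geq0$ forces $|x-y|\leq CL^{-2}\leq\varrho$. The same lemma and the H\"older continuity of $u$ then show that
\begin{equation}\label{layer}
\Phi(x,y)\leq C_1\varrho^{\eta/2}\qquad\text{if }\min\{d(x),d(y)\}\leq\varrho .
\end{equation}

Suppose that $\sup_U(u_K-v)>C_2\varrho^{\eta/2}$, with $C_2$ large in terms of $C_1$ and $\diam U$. Then Lemma \ref{lem:contact} applies to $W$, with $w=u_K$, and gives $|\CC|\geq c(\varrho/R)^n\geq L^{-5n}$. By Lemma \ref{lem:W3}, the set $\{\Psi\geq t\}\cap U_\varrho$ has measure at most $CL^{-6n}$. Hence there are $x\in\CC$ and a paraboloid $P$ with
\[|u_K-P|\leq t|\cdot-x|^3\qquad\text{in }B_{1/L}(x).\]
In particular, $F_K(D^2P,x)=0$ and $\|D^2P\|\leq C(L^2+t/L)\leq t$.

The lower bound for $W$ on $\CC$ gives $\sup_y\Phi(x,y)>C_1\varrho^{\eta/2}$. By \eqref{layer} and semicontinuity, this supremum is attained at some $y\in U_\varrho$, and $|x-y|\leq CL^{-2}$. Let $p$ be the slope associated with $x$. For $|e|<\delta$,
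\[\Phi(x+e,y+e)+\frac\varrho2|x+e|^2\leq W(x+e)\leq W(x)+p\cdot e .\]
Since $\delta\leq1/L$, it follows that
\[v(y+e)\geq v(y)+P(x+e)-P(x)-t\delta|e|^2+\frac\varrho2|e|^2+(\varrho x-p)\cdot e .\]
So $v$ is touched from below in $B_\delta(y)$ by a paraboloid with Hessian $A=D^2P+(\varrho-2t\delta)I$. Therefore
\[C\varrho^2\geq\omega(1+\|A\|)\geq F(A,y)\geq F_K(A,x)-L|x-y|\geq\frac{\lambda_0\varrho}2-\frac CL .\]
As $L\geq K^3$, this is impossible for large $K$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
We can now state the error estimate in full.

\begin{thm}\label{thm:full}
Assume (F1), (F2), (U1). Let $u$ be a solution of \eqref{eq} satisfying \eqref{R}, and suppose that
\[\beta>\vartheta\,\frac{1-\alpha}{2-\alpha},\]
where $\vartheta<1$ is the universal constant of Section \ref{sec:A}. If $\delta+\omega\leq\delta_0$, then every $(\delta,\omega)$-supersolution $v$ satisfies
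\[\sup_U(u-v)\leq\sup_{U\setminus U_\delta}(u-v)^++C(\delta+\omega)^\gamma .\]
The same bound holds for $v-u$ when $v$ is a $(\delta,\omega)$-subsolution. The exponent $\gamma>0$ depends only on $n,\lambda,\Lambda,\alpha,\beta,\eta$. The constants $C$ and $\delta_0$ depend also on $\kappa$, $N$ and $U$.
\end{thm}
\begin{proof}
We may assume that $\sup_{U\setminus U_\delta}(u-v)^+$ is finite. After adding this number to $v$, we may assume that it is zero. Take $K=(\delta+\omega)^{-1/m}$ and add the estimates of Propositions \ref{prop:A} and \ref{prop:B}. This gives the bound with $\gamma=\tau\eta/(2m)$. For subsolutions, apply it to $-u$, $-v$ and $-F(-X,x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In the first case, \eqref{R} holds with $\alpha=\alpha_0$, and $\beta\geq\frac12>\frac{1-\alpha_0}{2-\alpha_0}$. In the second case, \eqref{R} holds with the given $\alpha$. Since $\vartheta<1$, Theorem \ref{thm:full} applies in both cases, with $\omega=0$.
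\end{proof}

\section{Approximation schemes}\label{sec:schemes}
Let $\mathcal Z\subset U$ be any finite set. Its points in $U_\delta$ are called \emph{interior}. A scheme assigns a number $F_h[\varphi](x)$ to each function $\varphi$ on $\mathcal Z$ and each interior point $x$. We call it \emph{monotone, with stencil radius $\delta$ and consistency error $\omega$}, if:
\begin{itemize}
\item[(S1)] $F_h[\varphi](x)\leq F_h[\psi](x)$ whenever $\varphi\leq\psi$ on $\mathcal Z\cap B_\delta(x)$ and $\varphi(x)=\psi(x)$;
\item[(S2)] $|F_h[P](x)-F(D^2P,x)|\leq\omega(1+\|D^2P\|)$ for every paraboloid $P$.
\end{itemize}

\begin{thm}\label{thm:schemefull}
Under the hypotheses of Theorem \ref{thm:full}, assume (S1), (S2) and $\delta+\omega\leq\delta_0$. Suppose that $F_h[v_h]=0$ at the interior points and $|u-v_h|\leq b$ at the other points of $\mathcal Z$, where $b\geq0$. Then
\[\max_{\mathcal Z}|u-v_h|\leq b+C(\delta+\omega)^\gamma.\]
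\end{thm}
\begin{proof}
Extend $v_h$ by $+\infty$ to $U\setminus\mathcal Z$. The extension is lower semicontinuous. If $P$ touches it from below in $B_\delta(x)$, with $x\in U_\delta$, then $x\in\mathcal Z$, and (S1) gives $F_h[P](x)\leq0$. By (S2), the extension is a $(\delta,\omega)$-supersolution. In the same way, the extension by $-\infty$ is a $(\delta,\omega)$-subsolution. Apply Theorem \ref{thm:full} to both.
\end{proof}

Theorem \ref{thm:scheme} is the case $\mathcal Z=U\cap h\mathbb Z^n$ and $\delta+\omega=O(h)$. There $b$ is bounded by a multiple of a power of $h$, because $u-g$ is H\"older continuous and vanishes on $\partial U$.

\section{A solution with a large singular set}\label{sec:sing}
Write $X|_E$ for the restriction of the quadratic form $X$ to a subspace $E$. We measure indefiniteness by
\[\iota(X)=\min\{\lambda_{\max}(X),-\lambda_{\min}(X)\}.\]
The function $\iota$ is even and $1$-Lipschitz, and $\iota(X)\geq\iota(X|_E)$. If $\tr X=0$, then $\iota(X)\geq\|X\|/n$.

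\begin{prop}\label{prop:sing}
Let $k\geq3$, $n\geq k(2k+3)$, $\frac1{k-1}<\alpha<1$ and $\theta>0$. There are a closed set $\Sigma\subset\rr^n$, a function $u\in C^{1,\alpha}(\bar B_1)$ that is smooth in $B_1\setminus\Sigma$, and constants $C,c>0$ such that, with $d_\Sigma=\dist(\cdot,\Sigma)$:
\begin{itemize}
\item[(i)] $1+\|D^2u\|\geq c\,d_\Sigma^{\alpha-1}$ and $|D^3u|\leq Cd_\Sigma^{\alpha-2}$ in $B_1\setminus\Sigma$;
\item[(ii)] if $z,z'\in B_1\setminus\Sigma$ and $X=D^2u(z)-D^2u(z')$, then $|\tr X|\leq C\iota(X)$;
\item[(iii)] for each $z\in\Sigma\cap B_1$ and each choice of sign,
\[\limsup_{e\to0}\ \pm\frac{u(z+e)+u(z-e)-2u(z)}{|e|^{1+\alpha}}>0;\]
\item[(iv)] there is a probability measure $\nu$ supported in $\Sigma\cap B_{1/2}$ with $\nu(B_r(z))\leq Cr^{n-\theta}$ for all $z$ and all $r\leq2$.
\end{itemize}
\end{prop}

We give the construction for $n=k(2k+3)$, where we will have $\Sigma\subset B_{1/4}$. For larger $n$, add variables on which $u$ does not depend. Then replace $\Sigma$ by the corresponding cylinder, and $\nu$ by its product with normalized Lebesgue measure on a ball of radius $1/4$.

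\subsection{The building block}
Split $\rr^n=E_0\oplus\dots\oplus E_{k-1}$ into coordinate subspaces of dimension $2k+3$. Split each block further into coordinate subspaces $E_a=V_a\oplus\Pi_a$, with $\dim V_a=2k+1$ and $\dim\Pi_a=2$. Block indices are read modulo $k$. Let $Q_r=(-r,r)^n$.

\begin{lem}\label{lem:block}
There are $c_0>0$ and $0<2\rho<\sigma<1$, with $Q_\rho\subset B_{1/4}$, and functions $\phi_a\in C_c^\infty(Q_1)$ such that:
\begin{itemize}
\item[(a)] in $Q_\sigma$, $\phi_a$ is a harmonic polynomial of degree three, $D^2\phi_a|_{V_b}=0$ for $b\neq a$, and $D^2\phi_a(\xi)|_{V_a}=L_a\xi$, where $L_a$ is an injective linear map from $\rr^n$ to the traceless forms on $V_a$;
\item[(b)] $\iota\big((D^2\phi_a(\xi)-D^2\phi_a(\xi'))|_{E_a}\big)\geq c_0$ for all $\xi\in Q_\rho$ and $\xi'\in\rr^n\setminus Q_\sigma$.
\end{itemize}
\end{lem}
\begin{proof}
Let $p=2k+1$, and write $\xi=(x,y)\in V_a\times V_a^\perp$. The harmonic quadratic forms in $x$ make up a space of dimension $p(p+1)/2-1=n$. The cubic
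\[\pi(x)=x_1(x_2^2+\dots+x_p^2)-\tfrac{p-1}3x_1^3\]
is harmonic, and its $p$ partial derivatives are linearly independent. Complete them to a basis of that space with $q_1,\dots,q_{n-p}$, and set $P(\xi)=\pi(x)+\sum_ly_lq_l(x)$. Then $P$ is harmonic and affine in $y$. The map
\[L_a\xi:=D^2P(\xi)|_{V_a}=\sum_ix_iD^2(\partial_i\pi)+\sum_ly_lD^2q_l\]
is injective and has traceless values.

Choose $\chi\in C_c^\infty(Q_1)$ with $\chi=1$ on $Q_{1/2}$, and $q\in C_c^\infty(\rr^2)$ with $q(s)=s_1^2-s_2^2$ on $[-1,1]^2$. Let $\xi_\Pi$ be the component of $\xi$ in $\Pi_a$. For $\sigma<1/4$, put
\[\phi_a(\xi)=\chi(\xi)P(\xi)+\sigma^{3/2}\chi(2\xi)\,q(\xi_\Pi/\sigma).\]
Property (a) holds. For (b), let $Y=D^2\phi_a(0)-D^2\phi_a(\xi')$. The constants below do not depend on $\sigma$.

If $\xi'\in Q_{1/2}\setminus Q_\sigma$, then $Y|_{V_a}=-L_a\xi'+O(\sigma^{3/2})$. Hence $\iota(Y|_{V_a})\geq c\sigma-C\sigma^{3/2}$.

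If $\xi'\notin Q_{1/2}$, the second term of $\phi_a$ vanishes near $\xi'$. Hence $Y|_{\Pi_a}=\sigma^{-1/2}\operatorname{diag}(2,-2)+O(1)$.

Fix $\sigma$ small. Then $\iota(Y|_{E_a})\geq2c_0$ in both cases, for some $c_0>0$. Finally, choose $\rho$ by the continuity of $D^2\phi_a$ at $0$.
\end{proof}

\subsection{The iteration}
Let $M$ be a large integer. In the rest of this section, $C_0$ and $c_1$ denote positive constants independent of $M$ and $j$, while $C$ and $c$ may depend on $M$ but not on $j$. The symbol $o(1)$ refers to $M\to\infty$, uniformly in $j$.

Let $S_j$ be the diagonal matrix equal to $\frac\rho2I$ on $E_j$ and to $\frac\rho{2M}I$ on $E_j^\perp$. Put $T_0=I$ and $T_{j+1}=T_jS_j$. Then
\[T_{j+k}=\ell T_j,\qquad\text{where }\ell=(\rho/2)^kM^{1-k}.\]
Set $r_j=\ell^{j/k}$ and $\mu=\ell^{(1+\alpha)/k}$. Then $\mu^j=r_j^{1+\alpha}$ and $cr_jI\leq T_j\leq Cr_jI$. Our assumption on $\alpha$ gives $1<(1+\alpha)(k-1)/k<2$, so
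\begin{equation}\label{mu}
\mu M\to0\qquad\text{and}\qquad\mu M^2\to\infty\qquad\text{as }M\to\infty.
\end{equation}
Up to boundaries, $Q_{\rho/2}$ is tiled by translates of $S_jQ_1$. Let $\mathcal Y_j$ be the set of their centers.

We define boxes recursively. A box of generation $j$ has the form $B=z_B+T_jQ_1$, and carries the coordinates $\xi_B(z)=T_j^{-1}(z-z_B)$. Its \emph{core} is $\{\xi_B\in Q_\sigma\}$ and its \emph{inner core} is $\{\xi_B\in Q_\rho\}$. The only box of generation $0$ is $Q_1$, and by convention its core is all of $Q_1$.

Given $B$ of generation $j$, let $B^{(i)}$ be its ancestor of generation $j-ik$, for $0\leq i\leq j/k$, with $B^{(0)}=B$. Put
\[\Omega_j=\sum_i\ell^{(2-\alpha)i}\geq1,\qquad b_B=-\frac1{\Omega_j}\sum_i\ell^{(1-\alpha)i}\xi_{B^{(i)}}(z_B).\]
Since $\xi_{B^{(i)}}=\ell^i\xi_B+\xi_{B^{(i)}}(z_B)$, we have
\begin{equation}\label{shift}
\sum_i\ell^{(1-\alpha)i}\xi_{B^{(i)}}=\Omega_j(\xi_B-b_B).
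\end{equation}
The \emph{children} of $B$ are the boxes of generation $j+1$ centered at $z_B+T_j(b_B+\bar y)$, for $\bar y\in\mathcal Y_j$. The term $i=0$ in $b_B$ vanishes, so $|b_B|\leq C_0\ell^{1-\alpha}<\rho/2$ for large $M$. Thus the children are disjoint, and their closures lie in the inner core of $B$. The shift $b_B$ compensates for the Hessians of the earlier generations; see \eqref{label} below.

Let $f_0$ be the polynomial that agrees with $\phi_0$ in $Q_\sigma$. For $j\geq1$, let
\[f_j=\mu^j\sum_{B\text{ of generation }j}\phi_j\circ\xi_B .\]
Define
\[u_j=f_0+\dots+f_j,\qquad u=\lim_{j\to\infty}u_j,\qquad\Sigma=\bigcap_j\ \bigcup_{B\text{ of generation }j}B .\]
The set $\Sigma$ is compact and meets every box. In the core of a box of generation $j$, the function $u_j$ is a harmonic polynomial of degree at most three.

\subsection{Proof of Proposition \ref{prop:sing}}
\textbf{Step one: sizes.} In $Q_1$ we have $|D^if_j|\leq Cr_j^{1+\alpha-i}$ for $0\leq i\leq3$. Hence $u\in C^{1,\alpha}(\bar B_1)$, because
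\[\sum_j\min\{r_j^\alpha,r_j^{\alpha-1}|z-z'|\}\leq C|z-z'|^\alpha.\]
The \emph{depth} of $z\in B_1\setminus\Sigma$ is the last generation $j$ that has a box containing $z$. Near such a point $u=u_j$. The point lies outside all boxes of generation $j+1$, whose inner cores cover $\Sigma$. Consequently, at depth $j$,
\begin{equation}\label{depth}
cr_j\leq d_\Sigma\leq Cr_j,\qquad\|D^2u\|\leq Cr_j^{\alpha-1},\qquad|D^3u|\leq Cr_j^{\alpha-2}.
\end{equation}

Write $T_i=t_{i,j}I$ on $E_j$, and put $H_{i,j}=\mu^it_{i,j}^{-2}$ and $H_j=H_{j,j}$. Then $\|D^2f_i|_{E_j}\|\leq C_0H_{i,j}$ in $Q_1$, and $cr_j^{\alpha-1}\leq H_j\leq Cr_j^{\alpha-1}$. The definition of $S_i$ gives
\[H_{j+1,j}=4\rho^{-2}\mu H_j,\qquad H_{i-k,j}=\ell^{1-\alpha}H_{i,j},\qquad H_{i+1,j}=4\rho^{-2}\mu M^2H_{i,j}\quad(j-k<i<j).\]
By \eqref{mu}, generation $j$ therefore dominates the generations $0,\dots,j+1$ in the block $E_j$:
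\begin{equation}\label{dom}
H_{j+1,j}+\sum_{i<j}H_{i,j}=o(1)H_j .
\end{equation}
Apply Lemma \ref{lem:block}(b) with $\xi'\notin Q_1$. For large $M$, and $z$ in the inner core of a box of generation $j$, we obtain
\begin{equation}\label{lower}
\iota\big(D^2u_i(z)|_{E_j}\big)\geq\frac{c_0}2H_j\qquad\text{for }i=j,\ j+1 .
\end{equation}
A point of depth $j+1$ lies in such an inner core. So \eqref{depth} and \eqref{lower} prove (i); at depth $0$ the lower bound is trivial.

\textbf{Step two: differences of Hessians.} If $z$ and $z'$ both have depth $0$, then $\tr X=0$ and (ii) holds. Otherwise we may assume that $z$ has depth $j+1$ and $z'$ has depth at most $j+1$. Then $u=u_{j+1}$ near both points, and $z$ lies in the inner core of a box $B$ of generation $j$.

\emph{Case 1: $z'$ lies in no core of generation $j$.} Then $D^2f_j(z')|_{E_j}=H_jD^2\phi_j(\xi')|_{E_j}$ for some $\xi'\notin Q_\sigma$. (If $z'$ lies in no box of generation $j$, take any $\xi'\notin Q_1$.) Lemma \ref{lem:block}(b) and \eqref{dom} give $\iota(X)\geq c_0H_j/2$. By \eqref{depth}, $|\tr X|\leq CH_j$.

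\emph{Case 2: $z'$ lies in the core of a box $B'$ of generation $j$.} Put
\[y=\xi_B(z)-b_B,\qquad y'=\xi_{B'}(z')-b_{B'}.\]
By Lemma \ref{lem:block}(a), only the generations $j,j-k,j-2k,\dots$ contribute to $D^2u_j|_{V_j}$ at $z$ and $z'$. By \eqref{shift},
\begin{equation}\label{label}
D^2u_j(z)|_{V_j}=H_j\Omega_jL_jy,\qquad D^2u_j(z')|_{V_j}=H_j\Omega_jL_jy' .
\end{equation}
On $B$ we have $f_{j+1}=\mu^j\psi_j(\xi_B-b_B)$, and likewise on $B'$, with the same function
\[\psi_j=\mu\sum_{\bar y\in\mathcal Y_j}\phi_{j+1}\big(S_j^{-1}(\,\cdot-\bar y)\big).\]
The summands have disjoint supports. A derivative along $E_j$ costs a factor $2/\rho$, and any derivative costs at most $2M/\rho$. Hence $D^2\psi_j|_{V_j}$ is Lipschitz on $\rr^n$ with constant $C_0\mu M$. Since $L_j$ is injective with traceless values, \eqref{label} and \eqref{mu} give
\[\iota(X)\geq\iota(X|_{V_j})\geq(c_1-C_0\mu M)H_j|y-y'|\geq\frac{c_1}2H_j|y-y'|.\]
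On the other hand, $u_j$ is harmonic near $z$ and $z'$. So
\[|\tr X|=\mu^j\big|\tr\big(T_j^{-2}(D^2\psi_j(y)-D^2\psi_j(y'))\big)\big|\leq CH_j|y-y'|.\]
This proves (ii).

\textbf{Step three: points of $\Sigma$.} A point $z\in\Sigma$ lies in an inner core of every generation $j$. For a unit vector $\hat e\in E_j$, let $e=\rho T_j\hat e$. The points $z\pm e$ lie in the corresponding core, where $u_j$ is a cubic. Therefore
\[u_j(z+e)+u_j(z-e)-2u_j(z)=\rho^2t_{j,j}^2\,\langle D^2u_j(z)\hat e,\hat e\rangle .\]
By \eqref{lower}, we can choose $\hat e$ so that this quantity has a prescribed sign and absolute value at least $c_0\rho^2\mu^j/2$. Also $|u-u_j|\leq C_0\mu^{j+1}=o(1)\mu^j$ and $|e|^{1+\alpha}\leq C\mu^j$. This proves (iii).

\textbf{Step four: the measure.} Let $\nu$ be the probability measure on $\Sigma$ that gives equal mass to all boxes of the same generation. The children of a box fill the fraction $(\rho/2)^n$ of its volume. So for $B$ of generation $j$,
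\[\nu(B)=(2/\rho)^{nj}\frac{|B|}{|Q_1|}\leq r_j^{-\theta}|B|,\]
provided that $M$ is large. If $r_{j+1}<r\leq r_j$, the boxes of generation $j$ that meet $B_r(z)$ are disjoint and lie in $B_{Cr}(z)$. Summing over them proves (iv). \qed

\section{Proof of Theorem \ref{thm:counter}}\label{sec:counter}
Let $b=\beta/(1-\beta)$. The hypothesis on $\beta$ says that $\theta:=1-\alpha-b$ is positive. Take $u$, $\Sigma$ and $\nu$ from Proposition \ref{prop:sing}, with this $\theta$. The constants below may depend on these objects, but not on the small parameter $\tau$ introduced in Step two.

\textbf{Step one: a potential.} Let $G$ be the positive Green function of $B_1$, and set $w(z)=\int G(z,y)\,d\nu(y)$. Then $w>0$ in $B_1$, $w=0$ on $\partial B_1$, and $w$ is harmonic in $B_1\setminus\Sigma$. Up to a smooth function, $w$ is the Newtonian potential of $\nu$. Summing (iv) over dyadic annuli gives $w\in C^{1,1-\theta}(\bar B_1)$ and
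\[\|D^2w\|\leq Cd_\Sigma^{-\theta},\qquad|D^3w|\leq Cd_\Sigma^{-1-\theta}.\]
Put $H(z)=1+\|D^2u(z)\|$. By (i),
\begin{equation}\label{rel}
\|D^2w\|\leq Cd_\Sigma^{\,b}H,\qquad|D^3u|+|D^3w|\leq Cd_\Sigma^{\alpha-2}\leq CH/d_\Sigma .
\end{equation}

\textbf{Step two: compatibility of the Hessians.} Write $X=X^+-X^-$ for the decomposition into positive and negative parts. Let $C_*$ be the constant in (ii), let $\Lambda_1=2C_*+2$, and consider the Pucci operator
\[\PP(X)=\tr X^+-\Lambda_1\tr X^- .\]
It is Lipschitz, and $\PP(X)\leq\tr X$. If $X$ is as in (ii), then $\iota(X)\leq\tr X^-$ gives $\tr X^+\leq(C_*+1)\tr X^-$. Hence
\begin{equation}\label{strict}
\PP(X)\leq-\|X\|\qquad\text{for }X=D^2u(z)-D^2u(z').
\end{equation}

For small $\tau>0$, let $u^t=u+tw$ and
\[\mathcal A=\{(D^2u^t(z),z):\ |t|\leq\tau,\ z\in B_1\setminus\Sigma\}.\]
We claim that, with $\kappa_1=C\tau^{1-\beta}$,
\begin{equation}\label{compat}
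\PP(A-A')\leq\kappa_1|z-z'|^\beta(1+\|A\|)\qquad\text{for all }(A,z),(A',z')\in\mathcal A .
\end{equation}
Let $A=D^2u^t(z)$, $A'=D^2u^{t'}(z')$, $r=|z-z'|$ and $s=d_\Sigma(z)$. By \eqref{rel}, $H(z)\leq2(1+\|A\|)$ when $\tau$ is small. So it suffices to bound $\PP(A-A')$ by $C\tau^{1-\beta}r^\beta H(z)$. Note that $1-\beta=1/(1+b)$.

Suppose first that $r\leq\tau s^{1+b}$. Then $r\leq s/2$ and $r/s\leq\tau^{1-\beta}r^\beta$. We have
\[A-A'=(t-t')D^2w(z)+\big(D^2u^{t'}(z)-D^2u^{t'}(z')\big).\]
The first term is traceless, so $\PP$ is nonpositive on it. By \eqref{rel}, the second has norm at most $Cs^{\alpha-2}r\leq CH(z)r/s$. This gives the bound.

Suppose next that $r>\tau s^{1+b}$. Then $\tau s^b\leq\tau^{1-\beta}r^\beta$. Since $\beta<b<1$, also
\[\tau d_\Sigma(z')^b\leq\tau s^b+\tau r^b\leq C\tau^{1-\beta}r^\beta.\]
Let $X=D^2u(z)-D^2u(z')$, so that $H(z')\leq H(z)+\|X\|$. By \eqref{strict} and \eqref{rel},
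\[\PP(A-A')\leq-\|X\|+C\tau^{1-\beta}r^\beta\big(2H(z)+\|X\|\big)\leq C\tau^{1-\beta}r^\beta H(z)\]
for small $\tau$. This proves \eqref{compat}.

\textbf{Step three: the equation.} Fix $\tau$ so small that also $\kappa_1\leq1/4$, and define
\[F(X,x)=\sup_{(A',z')\in\mathcal A}\Big\{\PP(X-A')-\kappa_1|x-z'|^\beta(1+\|X\|)\Big\}.\]
For a fixed $(A,z)\in\mathcal A$ we have $\PP(X-A')\leq\PP(A-A')+n\Lambda_1\|X-A\|$. So the supremum is finite by \eqref{compat}. Each function in the braces satisfies (F1) with $\lambda=1/2$ and $\Lambda=n\Lambda_1+1$, and satisfies the H\"older condition in (F2) with constant $\kappa_1$. Both properties pass to the supremum. In particular $F(0,\cdot)$ is bounded, so $F$ satisfies (F1) and (F2).

Let $(A,z)\in\mathcal A$. Then $F(A,z)\leq0$ by \eqref{compat}, and $F(A,z)\geq0$ by the choice $(A',z')=(A,z)$. Thus every $u^t$ with $|t|\leq\tau$ is a classical solution in $B_1\setminus\Sigma$.

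The second differences of $w$ are $O(|e|^{2-\theta})$, and $2-\theta>1+\alpha$. Hence (iii) also holds for $u^t$. No $C^2$ function can then touch $u^t$ from above or from below at a point of $\Sigma$. So $u^t$ is a viscosity solution in all of $B_1$.

The functions $u^t$ belong to $C^{1,\alpha}(\bar B_1)$ and agree on $\partial B_1$. They are distinct because $w>0$ in $B_1$. \qed

\begin{rem}
By \eqref{strict} and (iii), $u$ itself is a viscosity solution of $F_0(D^2u)=0$, where $F_0(X)=\sup_{z\in B_1\setminus\Sigma}\PP(X-D^2u(z))$ is uniformly elliptic. It is twice differentiable at no point of $\Sigma\cap B_1$, and by (iv) this set has Hausdorff dimension at least $n-\theta$. Chu \cite{Chu} proved that the set of such points always has a positive universal codimension. For $n\geq27$, that codimension must therefore tend to zero as $\Lambda/\lambda\to\infty$.
\end{rem}

\end{document}
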